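\documentclass{amsart}

\usepackage{amsthm,amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Rat}{\mathbb Q}
\newcommand{\Complex}{\mathbb C}
\newcommand{\Os}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\Sz}{\mathfrak S}
\newcommand{\Ht}{\tilde H}
\newcommand{\la}{\lambda}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\floor}[1]{\lfloor#1\rfloor}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{The Verlinde series of Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A closed blow-up formula is proved for arbitrary multiplicative classes of
tautological sheaves on Hilbert schemes of points on a surface.
The generalised evaluation symmetry of Macdonald polynomials turns the
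localisation sums into fermionic sums, whose classical limit is a recurrence
that can be solved by determinants.
As a special case we prove the conjecture of G\"ottsche and Mellit for the last
unknown factor of the Verlinde series. The same formula gives the corresponding
factor of the Segre series in every rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth projective complex surface with canonical class $K$, and
$S^{[n]}$ its Hilbert scheme of $n$ points.
A class $V\in K(S)$ induces a tautological class $V^{[n]}$ on $S^{[n]}$.
If $V$ is a vector bundle, this is the bundle with fibre $H^0(V|_Z)$ at the
subscheme $Z$.
Put $E=\det\Os^{[n]}$ and, for a line bundle $L$ on $S$,
$L_{(n)}=\det L^{[n]}\otimes E^{-1}$.

In 2001 Ellingsrud, G\"ottsche and Lehn \cite{EGL} showed that for each $r\in\Z$
there are power series $A_r(w)$ and $B_r(w)$, independent of $S$ and $L$, such that
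\begin{equation}\label{EGL}
\sum_{n\geq 0} w^n\chi\bigl(S^{[n]},L_{(n)}\otimes E^r\bigr)
=(1-y)^{\chi(L)}\biggl(\frac{(1-y)^{r^2}}{1-r^2y}\biggr)^{\chi(\Os_S)/2}
A_r^{KL-K^2/2}B_r^{K^2},
\end{equation}
where
\begin{equation}\label{wy}
w=-y(1-y)^{r^2-1}.
\end{equation}
This is the Verlinde series of $S$.
One has $A_{-r}=1/A_r$ and $B_{-r}=B_r$, and both series equal $1$ for
$\abs{r}\leq 1$. Their determination for other $r$ was left open.

The problem is tied to that of the Segre numbers of tautological bundles.
For line bundles these were conjectured by Lehn \cite{Lehn} and established by
Marian, Oprea and Pandharipande \cite{MOP19} and Voisin \cite{Voisin}.
For higher rank, and for the conjectured link with \eqref{EGL}, see
\cite{Johnson,MOP22}.
G\"ottsche and Mellit \cite{GM} proved this link and found all the factors of both
series except the one with exponent $K^2$.
For that factor they conjectured a formula.
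Cavey \cite{Cavey} gave an explicit expression for the left side of \eqref{EGL} on
$\mathbb P^1\times\mathbb P^1$, which determines $B_r$ term by term.

Our first result is the conjecture of G\"ottsche and Mellit, who write $B_3$ and
$B_4$ for $A_r$ and $B_r$.

\begin{theorem}\label{thmV}
For $r\geq 2$ let $\alpha_1,\dots,\alpha_{r-1}$ be the Puiseux series in $y$ that
vanish at $y=0$ and solve
\begin{equation}\label{alpha}
y=\frac{\alpha^{r-1}(1-\alpha)^2}{(1-\alpha^r)^2}.
\end{equation}
Then, with $w$ as in \eqref{wy},
\begin{equation}\label{Ar}
A_r^2=\frac{(-1)^r\,y}{(1-y)^r\alpha_1\cdots\alpha_{r-1}}
\end{equation}
and
\begin{equation}\label{Br}
(A_r^rB_r)^8=\frac{(1-r^2y)^3}{(1-y)^{3r^2}}
\prod_{i,j=1}^{r-1}(1-\alpha_i\alpha_j)^2
\prod_{\substack{i,j=1\\ i\neq j}}^{r-1}(1-\alpha_i^r\alpha_j^r)^2.
\end{equation}
\end{theorem}

Equation \eqref{Ar} is a theorem of \cite{GM}, and \eqref{Br} is the conjecture.
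For $r=2$ we have $y=\alpha/(1+\alpha)^2$ and
\[
A_2=\frac{1+\alpha}{1+\alpha+\alpha^2},\qquad
B_2=(1-\alpha^3)A_2^{1/2}=1-\tfrac12w^2+\tfrac{11}{2}w^3+\cdots.
\]

Theorem~\ref{thmV} is a special case of a result in which the determinant is
replaced by any multiplicative class.
Let $f\in\Complex[[x-1]]$ with $f(1)\neq0$. Denote by $f(\cdot)$ the multiplicative
operation on $K$-theory with complex coefficients that sends a line bundle $\ell$ to
$f(\ell)$, and set
\[
I_S(V,L)=\sum_{n\geq0}w^n\chi\bigl(S^{[n]},f(V^{[n]})\otimes L_{(n)}\bigr).
\]
The series \eqref{EGL} is the case $f(x)=x$, $\rk V=r$, $V$ trivial.

To the series $F=f^{\rk V}$ we attach the following data.
Let $v$ be a formal variable, $\kappa\in1+v^2\Complex[[v^2]]$ and
\[
x(\zeta)=\kappa(1-v\zeta)(1-v/\zeta).
\]
Splitting $\log F(x(\zeta))$ by powers of $\zeta$ gives a unique factorisation
\[
F(x(\zeta))=F_0\,F_+(\zeta)F_+(1/\zeta),\qquad
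F_0\in\Complex[[v^2]],\quad F_+\in1+v\zeta\,\Complex[\zeta][[v]].
\]
We fix $\kappa$, and relate $v^2$ to $w$, by
\begin{equation}\label{kw}
\kappa(1-v^2)F_+(v)=1,\qquad w=-\kappa v^2/F_0.
\end{equation}
The first equation has a unique solution, found by $v$-adic iteration. Finally, let
\begin{equation}\label{Rdef}
H(\zeta)=(1-v\zeta)F_+(\zeta),\qquad
R(\zeta)=\frac{\zeta H(1/\zeta)-\zeta^{-1}H(\zeta)}{\zeta-\zeta^{-1}},
\end{equation}
and for a series $G$ with $\log G=\sum_{n\in\Z}\gamma_n\zeta^n$ let
\[
\Sz(G)=\exp\sum_{n\geq1}\Bigl(\frac n2\,\gamma_n^2-\gamma_{2n}\Bigr).
\]
In all our uses $\gamma_n=O(v^n)$, so that the sum converges.

\begin{theorem}\label{thmB}
Let $\pi:\hat S\to S$ be the blow-up of a point, with exceptional curve $C$.
For $j,m\in\Z$ let $\hat V=\pi^*V+m(\Os(C)-\Os)$ and $\hat L=\pi^*L\otimes\Os(jC)$.
Then
\[
\frac{I_{\hat S}(\hat V,\hat L)}{I_S(V,L)}
=\Sz\biggl(\frac{R(\zeta)}{x(\zeta)^j\,f(x(\zeta))^m}\biggr).
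\]
\end{theorem}

The functional $\Sz$ is the constant in the strong Szeg\H{o} theorem for the
symplectic group, see \cite{Johansson}.
If $G$ is a $\zeta$-independent multiple of
$\prod_i(1-\zeta_i\zeta)(1-\zeta_i/\zeta)\big/\prod_a(1-\eta_a\zeta)(1-\eta_a/\zeta)$,
then taking logarithms shows that
\begin{equation}\label{Sprod}
\Sz(G)=\frac{\prod_{i,a}(1-\zeta_i\eta_a)}
{\prod_{i\leq j}(1-\zeta_i\zeta_j)\prod_{a<b}(1-\eta_a\eta_b)}.
\end{equation}

By \cite[Theorems 4.1 and 4.2]{EGL}, whose proofs apply to any finite number of
tautological classes, $\log I_S(V,L)$ is a linear combination of the eight numbers
\begin{equation}\label{eight}
K^2,\quad KL,\quad L^2,\quad Kc_1(V),\quad Lc_1(V),\quad c_1(V)^2,\quad
\mathrm{ch}_2(V),\quad\chi(\Os_S),
\end{equation}
with coefficients that depend only on $f$ and $\rk V$.
As $j$ and $m$ vary, Theorem~\ref{thmB} expresses the first six coefficients in
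terms of the last two.
Those two can be read off on a K3 surface, and we do not compute them for general
$f$. Theorem~\ref{thmB} thus reduces every multiplicative tautological series on an
arbitrary surface to the K3 case.
A version for characteristic numbers is given in Section~\ref{SecSegre}.

Our starting point is the generalised evaluation symmetry for Macdonald polynomials,
which Warnaar \cite{W} summed against two Cauchy kernels to exchange two alphabets.
The same step converts the localisation sum for $I_S$ into a kernel for which
Carlsson and Mellit \cite{CM} have a combinatorial formula.
The symmetry was brought to the present problem in \cite{GM}, where a companion of
our Theorem~\ref{thmtrafo} is a main tool.
Comparing a plane with its blow-up is an idea from instanton counting \cite{NY}.
What we add is that this comparison leads to a boundary value problem for Hirota's
difference equation, and that the problem has an explicit solution.

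\section{Macdonald polynomials}

\subsection{Definitions and notation}

We follow \cite{Macdonald} for partitions and symmetric functions, and use plethystic
brackets, with $q,t,u,w,z_i$ treated as letters.
Let $\Exp[X]=\sum_{n\geq0}h_n[X]$ and $M=(1-q)(1-t)$.
For a square $s=(i,j)$ of $\la$, with arm-length $a(s)$ and leg-length $l(s)$, put
$x_s=q^{j-1}t^{i-1}$. Define
\begin{gather*}
D_\la=1-M\sum_{s\in\la}x_s,\qquad T_\la=\prod_{s\in\la}x_s,\\
N_\la=\prod_{s\in\la}\bigl(1-q^{a(s)+1}t^{-l(s)}\bigr)
\bigl(1-q^{-a(s)}t^{l(s)+1}\bigr).
\end{gather*}
The modified Macdonald polynomial is
$\Ht_\la[X]=t^{n(\la)}J_\la[X/(1-1/t);q,1/t]$.
Its Schur coefficients are polynomials in $q$ and $t$, and it satisfies \cite{GHT}
\begin{equation}\label{spec}
\Ht_\la[1-u]=\prod_{s\in\la}(1-ux_s)
\end{equation}
and the Cauchy identity
\begin{equation}\label{Cauchy}
e_n\Bigl[\frac{XY}{M}\Bigr]=\sum_{\abs\la=n}\frac{\Ht_\la[X]\Ht_\la[Y]}{T_\la N_\la}.
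\end{equation}
We will need the two series
\begin{align*}
\Omega(w,Z;q,t)&=\sum_\la\frac{w^{\abs\la}}{N_\la}
\prod_{s\in\la}\prod_{i=0}^{k-1}(1-z_ix_s),\\
\K(X,Y;q,t)&=\sum_\mu\frac{\Ht_\mu[X]\Ht_\mu[Y]}{N_\mu},
\end{align*}
where $Z=z_0+\cdots+z_{k-1}$ and $k\geq2$.
Both are symmetric in $q$ and $t$.
The letters $z_n$ are extended to all $n\in\Z$ by
\[
z_{n+k}=qz_n,
\]
and we write $Z_n=z_n+\cdots+z_{n+k-1}$.

\subsection{Generalised evaluation symmetry}

The following is \cite[Proposition 2.1]{W} with $t$ replaced by $1/t$ and
$u=at^{-n}$. Indeed, $1-1/t$ times the alphabet
$a\langle\la\rangle+(1-a)/(1-1/t)$ occurring there equals $1-uD_\la$.
In this normalisation it also appears in \cite{GHT}.

\begin{proposition}[Generalised evaluation symmetry]\label{propsym}
For all partitions $\la$ and $\mu$,
\[
\Ht_\la[1-u]\,\Ht_\mu[1-uD_\la]=\Ht_\mu[1-u]\,\Ht_\la[1-uD_\mu].
\]
\end{proposition}

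We use it as in the proof of \cite[Theorem 2.3]{W}.

\begin{theorem}\label{thmtrafo}
We have
\[
\Omega(w,Z;q,t)=\Exp\Bigl[\frac{w-Z}{M}\Bigr]\,\K(Z,1-w;q,t).
\]
\end{theorem}

\begin{proof}
Comparing top coefficients in $u$ in Proposition~\ref{propsym} and using
\eqref{spec}, we see that
\[
\mathsf S_{\la\mu}=(-1)^{\abs\mu}\Ht_\mu[-D_\la]/T_\mu
\]
is symmetric in $\la$ and $\mu$. By \eqref{Cauchy},
\[
\Exp\Bigl[\frac{ZD_\la}{M}\Bigr]=\sum_\mu\frac{\Ht_\mu[Z]}{N_\mu}\,\mathsf S_{\la\mu},
\qquad
\Exp\Bigl[\frac{wD_\mu}{M}\Bigr]=\sum_\la\frac{w^{\abs\la}}{N_\la}\,\mathsf S_{\mu\la}.
\]
Hence
\[
\sum_\la\frac{w^{\abs\la}}{N_\la}\Exp\Bigl[\frac{ZD_\la}{M}\Bigr]
=\sum_\mu\frac{\Ht_\mu[Z]}{N_\mu}\Exp\Bigl[\frac{wD_\mu}{M}\Bigr].
\]
The left side is $\Exp[Z/M]\,\Omega$. On the right,
$\Exp[wD_\mu/M]=\Exp[w/M]\Ht_\mu[1-w]$ by \eqref{spec}.
\end{proof}

\subsection{A fermionic sum}

Let $(t)_m=(1-t)\cdots(1-t^m)$, and let $\delta(\cdot)$ be $1$ for a true and $0$ for
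a false statement.
By \eqref{Cauchy}, the part of $\K(X,Y)$ of degree $N$ in $X$ is $\nabla e_N[XY/M]$.
The case of the first power of $\nabla$ in \cite[Theorem A]{CM}, with $q$ and $t$
interchanged, therefore reads
\begin{equation}\label{CM}
\K(X,Y;q,t)=\sum\frac{t^{\mathrm{dinv}}}{\prod_\nu(t)_{\nu}}
\prod_i q^{m_i}x_{a_i}y_{b_i},
\end{equation}
where
\[
\mathrm{dinv}=\sum_{i<j}\max\bigl\{m_j-m_i+\delta(a_i>a_j)+\delta(b_i>b_j),\,0\bigr\}.
\]
The sum is over finite multisets of triples
$(m_i,a_i,b_i)\in\Z_{\geq0}\times\Z_{>0}^2$, listed by decreasing $m$, with ties
broken by increasing $a$ and then by increasing $b$.
The index $\nu$ runs over the multiplicities of the distinct triples.

For variables $u_n,u_n'$ $(n\geq0)$ define
\[
\Phi=\sum_{m,m'}\;\prod_{n\geq0}
\frac{u_n^{m_n}(u_n')^{m_n'}}{(t)_{m_n}(t)_{m_n'}}\;
t^{\binom{m_n}{2}+(m_n+m_n')(m_{n-1}+\cdots+m_{n-k+1})},
\]
summed over finitely supported sequences of nonnegative integers, with $m_n=0$ for
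$n<0$.

\begin{proposition}\label{propferm}
As a series in $q$, $\K(Z,1-w;q,t)$ equals $\Phi$ at $u_n=-wz_n$, $u_n'=z_n$.
\end{proposition}

\begin{proof}
In \eqref{CM} take $x_a=z_{k-a}$ for $1\leq a\leq k$ and put $n_i=km_i+k-a_i$.
Then $q^{m_i}x_{a_i}=z_{n_i}$ and $n_1\geq n_2\geq\cdots$.
A pair $i<j$ contributes $\delta(b_i>b_j)$ to dinv if $n_i-n_j<k$, and nothing
otherwise.
Inversions of the rearrangements of a word are counted by a $t$-multinomial
coefficient, so we may drop the ordering of the $b_i$:
\[
\K(Z,Y)=\sum_{n_1\geq n_2\geq\cdots\geq0}
\frac{\prod_iz_{n_i}}{\prod_n(t)_{\#\{i\,:\,n_i=n\}}}
\sum_b t^{\#\{i<j\,:\,n_i-n_j<k,\ b_i>b_j\}}\prod_iy_{b_i}.
\]
The exponent of $t$ depends only on the standardisation of the word $b$.
By superisation \cite[Section 4]{HHL}, the value at $Y=1-w$ is therefore obtained
by letting the $b_i$ range over two letters $\bar1<1$, of weights $-w$ and $1$, and
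counting two letters $\bar1$ as an inversion.
A pair $i<j$ with $n_i-n_j<k$ is then counted exactly when $b_j=\bar1$.

Suppose that among the $i$ with $n_i=n$ there are $m_n$ letters $\bar1$ and $m_n'$
letters $1$.
Summing over their arrangements gives
$t^{\binom{m_n}{2}}(t)_{m_n+m_n'}/\bigl((t)_{m_n}(t)_{m_n'}\bigr)$.
The pairs with $n_i=n>n_j$ contribute $(m_n+m_n')(m_{n-1}+\cdots+m_{n-k+1})$ to the
exponent of $t$.
\end{proof}

\subsection{Two specialisations}

The rest of the proof revolves around the recurrence
\begin{equation}\label{rec}
\begin{split}
1-\xi_n&=-wz_n\prod_{\abs d<k}\xi_{n+d}\prod_{d=1}^{k-1}\xi_{n+d}',\\
1-\xi_n'&=z_n\prod_{d=1}^{k-1}\xi_{n-d}.
\end{split}
\end{equation}
We impose it either on the \emph{line} $n\in\Z$, or on the \emph{half-line} $n\geq0$
with $\xi_n=1$ for $n<0$.
After $\xi'$ is eliminated, $1-\xi_n$ is $w$ times a polynomial in the $z$'s and the
$\xi_{n+d}$ with $\abs d<k$.
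Both problems thus have a unique solution in power series in $w$, with coefficients
polynomial in the $z_n$.
We denote the solution on the half-line by $(\xi_n,\xi_n')$ and the solution on the
line by $(\bar\xi_n,\bar\xi_n')$. Induction on $d$ gives
\begin{equation}\label{close}
\xi_n\equiv\bar\xi_n\pmod{w^d}\qquad\text{for $n\geq kd$}.
\end{equation}

The half-line problem describes $\Phi$ at $t=1$.
The argument is a familiar one for sums of this shape, compare \cite{KS}.

\begin{lemma}\label{lemNS}
For a sequence of integers $(h_n)_{n\geq0}$ let $\Phi^h$ be obtained from $\Phi$ by
multiplying $u_n$ and $u_n'$ by $t^{h_n}$.
Then $\Phi^h/\Phi$ has coefficients in $\Z[t^{\pm1}]$.
At $t=1$, $u_n=-wz_n$, $u_n'=z_n$ it equals $\prod_{n\geq0}(\xi_n\xi_n')^{h_n}$.
\end{lemma}

\begin{proof}
Let $\mathsf T_n$ and $\mathsf T_n'$ multiply $u_n$ and $u_n'$ by $t$, with
$\mathsf T_n=1$ for $n<0$. Shifting $m_n$ or $m_n'$ by one in $\Phi$ gives
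\[
(1-\mathsf T_n)\Phi=u_n\prod_{\abs d<k}\mathsf T_{n+d}
\prod_{d=1}^{k-1}\mathsf T_{n+d}'\,\Phi,\qquad
(1-\mathsf T_n')\Phi=u_n'\prod_{d=1}^{k-1}\mathsf T_{n-d}\,\Phi.
\]
Put $\varrho_n=\mathsf T_n\Phi/\Phi$ and $\varrho_n'=\mathsf T_n'\Phi/\Phi$.
For any monomial $\mathsf T$ in the shifts, $\mathsf T\Phi/\Phi$ is a product of
shifted copies of the $\varrho_n^{\pm1}$ and $(\varrho_n')^{\pm1}$.
Dividing the two equations by $\Phi$ and using induction on the total degree, we find
that $\varrho_n$ and $\varrho_n'$ have coefficients in $\Z[t^{\pm1}]$.
At $t=1$ the shifts are trivial and the equations become \eqref{rec}.
Each coefficient of $\Phi^h/\Phi$ involves finitely many $h_n$, so the lemma follows.
\end{proof}

We next show that the problem on the line describes $\K$ at $qt=1$.
For a pair of sequences $\theta=(\theta^0_n,\theta^1_n)$ define
\[
\partial_n\theta=\frac{\theta^0_{n+1}\theta^1_n}{\theta^0_n\theta^1_{n+1}},\qquad
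\partial_n'\theta=\frac{\theta^0_{n-k}\theta^1_{n+1}}{\theta^0_{n-k+1}\theta^1_n}.
\]
By telescoping,
\begin{equation}\label{tele}
\prod_{\abs d<k}\partial_{n+d}\theta\prod_{d=1}^{k-1}\partial_{n+d}'\theta
=\frac{\theta^0_{n+k}\theta^1_{n-k+1}}{\theta^0_n\theta^1_{n+1}},\qquad
\prod_{d=1}^{k-1}\partial_{n-d}\theta
=\frac{\theta^0_n\theta^1_{n-k+1}}{\theta^0_{n-k+1}\theta^1_n}.
\end{equation}
If $\theta^0_n$ and $\theta^1_n$ tend to $1$ as $n\to\infty$, in the topology of some
valuation, then
$\prod_{n\geq N}\partial_n\theta\,\partial_n'\theta=\theta^0_{N-k}/\theta^0_N$.
Multiplying this over $N=k-p,2k-p,\dots$ gives
\begin{equation}\label{corner}
\prod_{n\geq0}\bigl(\partial_n\theta\,\partial_n'\theta\bigr)^{\floor{(n+p)/k}}
=\theta^0_{-p}\qquad(0\leq p\leq k).
\end{equation}

\begin{lemma}\label{lemToda}
Let $\tau^0_n=\K(Z_n,1-w;q,1/q)$ and $\tau^1_n=\K(Z_n,1-w/q;q,1/q)$.
Then $\bar\xi_n=\partial_n\tau$ and $\bar\xi_n'=\partial_n'\tau$.
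\end{lemma}

\begin{proof}
At $t=1/q$ we have
$\Ht_\mu[X]=q^{-n(\mu)}s_\mu[X/(1-q)]\prod_{s\in\mu}(1-q^{a(s)+l(s)+1})$.
Hence $\K(X,Y;q,1/q)=\Theta\bigl(X/(1-q),Y/(1-q)\bigr)$, where
\[
\Theta(A,B)=\sum_\mu s_\mu[A]\,s_\mu[B]\prod_{(i,j)\in\mu}\bigl(-q^{j-i+1}\bigr).
\]
This is a hypergeometric tau function in the sense of \cite{OS}.
For letters $a$ and $b$ it satisfies the Toda equation
\begin{multline}\label{Toda}
\Theta(A+a,B+b)\,\Theta(A,B)-\Theta(A+a,B)\,\Theta(A,B+b)\\
=-qab\;\Theta\bigl(q(A+a),B+b\bigr)\,\Theta(A/q,B).
\end{multline}
To see this, fix $N$ and let $\phi(u)=\sum_{n\geq0}\phi_nu^n$ with $\phi_0=1$ and
$\phi_n/\phi_{n-1}=-q^{n-N+1}$.
For alphabets of $l$ letters, the Cauchy--Binet formula gives
\[
\det\bigl(\phi(a_ib_j)\bigr)
=\phi_0\cdots\phi_{l-1}\,\Delta(A)\Delta(B)\,\Theta(q^{l-N}A,B),
\]
where $\Delta$ is the Vandermonde product.
Apply the Desnanot--Jacobi identity to this determinant for the alphabets $A+a+0$ and
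$B+b+0$, where $A$ and $B$ have $N-1$ letters.
Since $\phi_N/\phi_{N-1}=-q$, the result is \eqref{Toda}, and $N$ is arbitrary.

Now take $A=Z_{n+1}/(1-q)$, $a=z_n$ and $B=(1-w/q)/(1-q)$, so that $A+a=Z_n/(1-q)$.
The choices $b=w/q$ and $b=1/q$ give, respectively,
\begin{align*}
\tau^0_n\tau^1_{n+1}-\tau^0_{n+1}\tau^1_n&=-wz_n\,\tau^0_{n+k}\tau^1_{n-k+1},\\
\tau^0_{n-k+1}\tau^1_n-\tau^0_{n-k}\tau^1_{n+1}&=z_n\,\tau^0_n\tau^1_{n-k+1}.
\end{align*}
By \eqref{tele} these say that $(\partial_n\tau,\partial_n'\tau)$ solves \eqref{rec}
on the line.
\end{proof}

\section{The blow-up formula}

\subsection{Reduction to the recurrence}\label{Secred}

The blow-up in Theorem~\ref{thmB} changes the numbers \eqref{eight} by amounts that
depend only on $j$ and $m$.
We may therefore take $S=\mathbb P^2$, with $V$ and $L$ trivial.
Put $F_1=x^jf^m$ and $F_2=F/F_1$.
Since $L_{(n)}=\det L^{[n]}\otimes E^{-1}$, the ratio to be computed is
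\[
\mathcal B=
\frac{\sum_nw^n\chi\bigl(\hat S^{[n]},F_1(\Os(C)^{[n]})\otimes F_2(\Os^{[n]})\bigr)}
{\sum_nw^n\chi\bigl(S^{[n]},F(\Os^{[n]})\bigr)}.
\]
We will show that
\begin{equation}\label{goal}
\mathcal B=\Sz\bigl(R(\zeta)/F_1(x(\zeta))\bigr)
\end{equation}
for any invertible $F_1,F_2\in\Complex[[x-1]]$ with product $F$.

On either side, the coefficient of $w^n$ depends on finitely many Taylor
coefficients of $F_1$ and $F_2$ at $x=1$.
Multiplying $F_1$ or $F_2$ by a constant rescales $w$ in the same way on both sides.
It thus suffices to treat
\begin{equation}\label{poly}
F=\prod_{i=0}^{k-1}(1-z_ix),\qquad F_1=\prod_{i=k-p}^{k-1}(1-z_ix),
\end{equation}
where $k\geq2$, $0\leq p\leq k$ and $z_i\in\Complex\setminus\{0,1\}$.

\begin{proposition}\label{propB}
For $F$ and $F_1$ as in \eqref{poly},
\[
\mathcal B=\prod_{n\geq0}
\biggl(\frac{\bar\xi_n\bar\xi_n'}{\xi_n\xi_n'}\biggr)^{\floor{(n+p)/k}}\bigg|_{q=1}.
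\]
\end{proposition}

\begin{proof}
Regard the $z_i$ as variables. Let the two-dimensional torus act on $\mathbb P^2$,
fixing the point that is blown up, with local coordinates of weights $q$ and $t$.
At the fixed point $\la$ of $(\Complex^2)^{[n]}$, the fibre of $\Os^{[n]}$ has weights
$x_s$, and the localisation denominator is $N_\la$, see \cite{Haiman}.

The curve $C$ contains two fixed points, with coordinate weights $(q/t,t)$ and
$(q,t/q)$. There $\Os(C)$ has weights $1/t$ and $1/q$ respectively.
The other fixed points contribute the same factors for $S$ and $\hat S$.
The equivariant version of $\mathcal B$ is therefore
\[
\mathcal B(q,t)=
\frac{\Omega(w,Z^{(t)};q/t,t)\;\Omega(w,Z^{(q)};q,t/q)}{\Omega(w,Z;q,t)},
\]
where $Z^{(s)}$ is $Z$ with its last $p$ letters divided by $s$.
Both surfaces are projective, so the coefficients of $\mathcal B(q,t)$ are Laurent
polynomials in $q$ and $t$. We may thus compute $\mathcal B$ by setting first $t=1$
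and then $q=1$.

For $e=0$ and $e=1$,
\[
\frac{t^{-e}}{(1-q/t)(1-t)}+\frac{q^{-e}}{(1-q)(1-t/q)}=\frac1M.
\]
Hence the prefactors in Theorem~\ref{thmtrafo} cancel, and
\[
\mathcal B(q,t)=\frac{\K(Z^{(t)},1-w;q/t,t)}{\K(Z,1-w;q,t)}\cdot\K(Z^{(q)},1-w;q,t/q).
\]
Expand both factors in powers of $q$.
By Proposition~\ref{propferm} the first factor is $\Phi^h/\Phi$ with
$h_n=-\floor{(n+p)/k}$, so Lemma~\ref{lemNS} applies to it.
In the second factor, every binomial in the denominators involves a nonzero power of
$q$. Both factors thus have coefficients in $\Rat[t^{\pm1}]((q))$, and we may set
$t=1$ in each.

Since $Z^{(q)}=Z_{-p}$, the second factor becomes $\tau^0_{-p}$.
The $\tau^0_n$ and $\tau^1_n$ tend $q$-adically to $1$, so Lemma~\ref{lemToda} and
\eqref{corner} give
$\tau^0_{-p}=\prod_{n\geq0}(\bar\xi_n\bar\xi_n')^{\floor{(n+p)/k}}$.
This proves that $\mathcal B(q,1)$ is the stated product.

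By \eqref{close} and the second equation in \eqref{rec}, only finitely many factors
differ from $1$ modulo any power of $w$.
Their coefficients are rational functions whose denominators are products of the
$1-z_n$. We may therefore put $q=1$ and give the $z_i$ their complex values.
\end{proof}

\subsection{Solution of the recurrence}\label{Secsol}

From now on $q=1$, so that $z_{n+k}=z_n$. Put
\[
y=v^2,\qquad c=1-y,\qquad P=1-v/\zeta,\qquad Q=1-v\zeta.
\]
Then $x(\zeta)=\kappa PQ$ and
\begin{equation}\label{PQ}
P+Q=PQ+c,\qquad P-c=Q(P-1),\qquad Q-c=P(Q-1).
\end{equation}
Let $a_n\in\Complex[[y]]$ be the solution of $\kappa z_na(c-a)=1-a$ with constant term
$1/z_n$. It exists because $1/z_n$ is a simple root at $y=0$. By \eqref{PQ},
\[
1-z_nx(\zeta)=\frac{(P-a_n)(Q-a_n)}{a_n(a_n-c)},
\]
so that, with products over $0\leq i<k$,
\[
F_+(\zeta)=\prod_i\frac{Q-a_i}{1-a_i},\qquad F_0=\prod_i\frac{(1-a_i)^2}{a_i(a_i-c)}.
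\]
The relations \eqref{kw} become
\[
\kappa c=\prod_i\frac{1-a_i}{c-a_i},\qquad y=-wc\prod_i\frac{a_i-1}{a_i}.
\]
It follows that the solution on the line is
\begin{equation}\label{bulk}
\bar\xi_n=\frac{1-a_n}{c-a_n},\qquad\bar\xi_n'=\frac{a_n-c}{a_n}.
\end{equation}
Indeed, for these values the right side of the second equation in \eqref{rec} is
$z_n\kappa c/\bar\xi_n=c/a_n=1-\bar\xi_n'$.
The right side of the first is then $(c/a_n)\cdot y/(c\,\bar\xi_n')=1-\bar\xi_n$.

We now work in the field of Puiseux series in $v$.
Write $H=\sum_{l=0}^{k+1}H_l\zeta^l$.
Then $H_l$ has valuation at least $l$, with equality for $l=k+1$, and
\[
R(\zeta)=1-\sum_{l=2}^{k+1}H_l\,\frac{\zeta^{l-1}-\zeta^{1-l}}{\zeta-\zeta^{-1}}.
\]
The Newton polygon shows that $R$ has $k-1$ zeros $\zeta_1,\dots,\zeta_{k-1}$ of
valuation $(k+1)/(k-1)$, with distinct leading coefficients, and that
\begin{equation}\label{Rfac}
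R(\zeta)=R_0\prod_{i=1}^{k-1}(1-\zeta_i\zeta)(1-\zeta_i/\zeta)
\end{equation}
with $R_0$ independent of $\zeta$.
Let $P_i$ and $Q_i$ be the values of $P$ and $Q$ at $\zeta_i$.
The $Q_i$ have leading term $1$.
The $P_i$ have valuation $-2/(k-1)$ and distinct leading coefficients.

For a rational function $g(s)$ that is finite and nonzero at all $P_i$ and $Q_i$,
define
\[
\sigma[g]=\frac{\det\bigl(P_i^{l-1}g(P_i)-Q_i^{l-1}g(Q_i)\bigr)}
{\det\bigl(P_i^{l-1}g(P_i)\bigr)},
\]
where $1\leq i,l\leq k-1$.
This depends only on the ratios $g(Q_i)/g(P_i)$, and we write $g\sim\tilde g$ if two
functions have the same ratios. We have
\begin{equation}\label{sim}
s(s-c)\sim s-1,\qquad\prod_{i=0}^{k-1}(s-a_i)\sim s-c.
\end{equation}
The first relation follows from \eqref{PQ}.
For the second, $R(\zeta)=0$ says that $\prod_i(Q-a_i)/(P-a_i)=\zeta^2P/Q$, and by
\eqref{PQ} this is $(Q-c)/(P-c)$.

The next lemma is the Casoratian solution of the Hirota--Miwa equation, see
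\cite{Miwa,OHTI}.

\begin{lemma}\label{lemHM}
For scalars $e_1,e_2,e_3$ distinct from the $P_i$ and $Q_i$,
\[
\sum_{\mathrm{cyclic}}(e_1-e_2)\,\sigma[(s-e_1)(s-e_2)g]\;\sigma[(s-e_3)g]=0.
\]
\end{lemma}

\begin{proof}
The three terms have the same denominator, so it suffices to prove the identity for
the numerator $D[g]$ of $\sigma[g]$.
On polynomials $\psi$ of degree at most $k$, consider the $k-1$ functionals
$\psi\mapsto(\psi g)(P_i)-(\psi g)(Q_i)$.
Let $[e,e']$ be the determinant, in the monomial basis, of these functionals together
with evaluation at $e$ and at $e'$. Here evaluation at $\infty$ means the coefficient
of $s^k$. Unitriangular changes of basis give
\[
[e,e']=\pm(e-e')D[(s-e)(s-e')g],\qquad[e,\infty]=\pm D[(s-e)g],
\]
with signs depending only on $k$.
The claim is the Pl\"ucker relation $\sum_{\mathrm{cyclic}}[e_1,e_2][e_3,\infty]=0$.
\end{proof}

Define $g_n$ for $n\in\Z$ by $g_{-k}=1$ and $g_{n+1}=(s-a_n)g_n$, and put
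\[
\sigma^0_n=\sigma[sg_n],\qquad\sigma^1_n=\sigma[g_n].
\]
We need two properties of these sequences.

First, if $g$ is monic of degree $d\geq1$ with zeros in $\Complex[[y]]$, then
$\sigma[g]-1$ has valuation at least $2d/(k-1)$.
To see this, expand the numerator by rows.
Apart from the term $1$, each term is a nonempty product of ratios $g(Q_i)/g(P_i)$
times a quotient of Vandermonde products, and this quotient has nonnegative
valuation.
Hence $\sigma^0_n$ for $n\geq-k$ and $\sigma^1_n$ for $n>-k$ are units, and both tend
to $1$ as $n\to\infty$.

Second,
\begin{equation}\label{zeros}
\sigma^1_n=0\qquad\text{for $-2k+2\leq n\leq-k$}.
\end{equation}
For such $n$, $1/g_n$ is a polynomial of degree at most $k-2$.
Its coefficients give a vanishing linear combination of the columns in the numerator.

\begin{proposition}\label{propsol}
The solution of \eqref{rec} on the half-line is
\[
\xi_n=\bar\xi_n\,\partial_n\sigma,\qquad\xi_n'=\bar\xi_n'\,\partial_n'\sigma
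\qquad(n\geq0).
\]
\end{proposition}

\begin{proof}
By \eqref{sim}, $(s-c)g_n\sim g_{n+k}$ and $(s-1)g_n\sim sg_{n+k}$.
Apply Lemma~\ref{lemHM} with $g=g_{n-k}$, taking $(e_1,e_2,e_3)$ to be $(a_n,1,c)$ and
then $(a_n,0,c)$. This gives
\begin{align*}
(a_n-1)\sigma^0_{n+1}\sigma^1_n+y\,\sigma^0_{n+k}\sigma^1_{n-k+1}
+(c-a_n)\sigma^0_n\sigma^1_{n+1}&=0,\\
a_n\sigma^0_{n-k+1}\sigma^1_n-c\,\sigma^0_n\sigma^1_{n-k+1}
+(c-a_n)\sigma^0_{n-k}\sigma^1_{n+1}&=0.
\end{align*}
By \eqref{bulk} these can be written as
\begin{align*}
1-\bar\xi_n\,\partial_n\sigma
&=(1-\bar\xi_n)\,\frac{\sigma^0_{n+k}\sigma^1_{n-k+1}}{\sigma^0_n\sigma^1_{n+1}}
&&(n>-k),\\
1-\bar\xi_n'\,\partial_n'\sigma
&=(1-\bar\xi_n')\,\frac{\sigma^0_n\sigma^1_{n-k+1}}{\sigma^0_{n-k+1}\sigma^1_n}
&&(n\geq0).
\end{align*}
For $-k<n<0$ the first equation and \eqref{zeros} give
$\bar\xi_n\partial_n\sigma=1$, which is the boundary condition.
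For $n\geq0$ the two equations are \eqref{rec}, by \eqref{tele} and because
$(\bar\xi,\bar\xi')$ satisfies \eqref{rec}.
Since $w$ has positive valuation, the half-line problem has only one solution with
entries of nonnegative valuation.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}

Propositions~\ref{propB} and \ref{propsol}, together with \eqref{corner}, show that
\begin{equation}\label{Bsigma}
\mathcal B=1/\sigma^0_{-p}.
\end{equation}
It remains to evaluate this determinant.

Let $\eta_1,\dots,\eta_p$ be the numbers $v/(1-a_i)$ for $k-p\leq i<k$, and let
$G(\zeta)=\prod_a(1-\eta_a\zeta)$.
Then $F_1(x(\zeta))$ is a $\zeta$-independent multiple of $G(\zeta)G(1/\zeta)$.
By \eqref{sim},
\[
g:=sg_{-p}\sim\frac{s-1}{(s-a_{k-p})\cdots(s-a_{k-1})},\qquad\text{so that}\qquad
\frac{g(Q_i)}{g(P_i)}=\zeta_i^2\,\frac{G(1/\zeta_i)}{G(\zeta_i)}.
\]
In both determinants defining $\sigma[g]$, change the basis $s^{l-1}$ to
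$((1-s)/v)^{l-1}$. We obtain
\begin{equation}\label{det}
\sigma^0_{-p}=
\frac{\det\bigl(\zeta_i^{-l}G(\zeta_i)-\zeta_i^lG(1/\zeta_i)\bigr)}
{\det(\zeta_i^{-l})\prod_iG(\zeta_i)},\qquad1\leq i,l\leq k-1.
\end{equation}

Regard the $\zeta_i$ and $\eta_a$ as indeterminates. We may assume that $p=k$, since
surplus $\eta_a$ can be set to zero.
Each entry in the numerator is a combination of the $\zeta_i^{-l}-\zeta_i^l$ with
$1\leq l\leq k-1$.
The numerator is therefore a polynomial $d(\eta)$ times the symplectic Weyl
denominator
\[
\det(\zeta_i^{-l}-\zeta_i^l)=\det(\zeta_i^{-l})\prod_{i\leq j}(1-\zeta_i\zeta_j).
\]
To find $d(\eta)$, put $\zeta_i=\eta_i$ for $1\leq i\leq k-1$.
Then $G(1/\zeta_i)=0$, so that \eqref{det} equals $1$. Hence
\[
d(\eta)=\frac{\prod_{i<k}G(\eta_i)}{\prod_{i\leq j<k}(1-\eta_i\eta_j)}
=\prod_{a<b}(1-\eta_a\eta_b),
\]
and
\[
\sigma^0_{-p}=
\frac{\prod_{i\leq j}(1-\zeta_i\zeta_j)\prod_{a<b}(1-\eta_a\eta_b)}
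{\prod_{i,a}(1-\zeta_i\eta_a)}.
\]
In view of \eqref{Sprod}, \eqref{Rfac} and \eqref{Bsigma}, this proves \eqref{goal}
and hence Theorem~\ref{thmB}. \qed

\section{The Verlinde and Segre series}

\subsection{Proof of Theorem~\ref{thmV}}

Take $f(x)=x$ and $V=\Os^{\oplus r}$ with $r\geq2$.
Then $F_+=Q^r$ and $F_0=\kappa^r$, so \eqref{kw} gives $\kappa=c^{-r-1}$ and the change
of variables \eqref{wy}.
Moreover $H=Q^{r+1}$, and the description of the zeros of $R$ in
Section~\ref{Secsol} applies with $k=r$.
Throughout this proof, indices run from $1$ to $r-1$.

For $m=0$ and $j\in\{0,1\}$, the blow-up fixes $\chi(L)$ and $\chi(\Os_S)$, lowers
$K^2$ by $1$ and lowers $KL$ by $j$.
By \eqref{EGL}, Theorem~\ref{thmB} and \eqref{Sprod},
\[
A_r^{1/2-j}B_r^{-1}=W^{-1}\prod_iQ_i^j,\qquad\text{where}\quad
W=\prod_{i\leq l}(1-\zeta_i\zeta_l).
\]
We thus have the closed forms
\begin{equation}\label{AB}
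A_r=\prod_iQ_i^{-1},\qquad B_r=A_r^{1/2}\,W.
\end{equation}
The rest of the proof rewrites these in terms of the roots of \eqref{alpha}.

Put $\alpha_i=Q_i/P_i$ and $\beta_i=\alpha_i^r$.
The equation $R(\zeta_i)=0$ says that $\zeta_i^2=\alpha_i\beta_i$.
Solving $Q_i=\alpha_iP_i$ and $1-Q_i=\zeta_i^2(1-P_i)$ gives
\begin{equation}\label{Qi}
1-\zeta_i^2=Q_i(1-\beta_i),\qquad
y=(1-P_i)(1-Q_i)=\frac{\beta_i(1-\alpha_i)^2}{\alpha_i(1-\beta_i)^2}.
\end{equation}
The $\alpha_i$ are distinct and have positive valuation, so they are the series in
Theorem~\ref{thmV}.

Since $P+Q=PQ+c$, we may view $R$ as a polynomial in $\omega=PQ$:
\[
R=\Psi(\omega):=\frac{(1-Q)P^{r+1}-(1-P)Q^{r+1}}{P-Q}.
\]
It has degree $r-1$, leading coefficient $-y$ and zeros $\omega_i=P_iQ_i$.
Taking $(P,Q)=(c,0)$ gives $\Psi(0)=c^r$, so that $\prod_i\omega_i=(-1)^rc^r/y$.
As $\alpha_i=Q_i^2/\omega_i$, we obtain
\[
\prod_i\alpha_i=(-1)^r\,y\,c^{-r}A_r^{-2},
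\]
which is \eqref{Ar}.

Comparing zeros and top coefficients, we now find
\[
1-y\,\frac{\alpha^r+\alpha^{-r}-2}{\alpha+\alpha^{-1}-2}
=c^rA_r^2\prod_i(1-\alpha_i\alpha)(1-\alpha_i/\alpha).
\]
At $\alpha=1$ this evaluates $\prod_i(1-\alpha_i)^2$.
Combined with \eqref{Qi} and \eqref{Ar}, it yields
\begin{equation}\label{beta}
\prod_i(1-\beta_i)^2=(1-r^2y)\,c^{-r^2}A_r^{-2r}.
\end{equation}

Next we claim that
\begin{equation}\label{pair}
(1-\alpha_i\alpha_l)(1-\beta_i\beta_l)
=(1-\zeta_i\zeta_l)^2\Bigl(1-\frac{c^2}{\omega_i\omega_l}\Bigr).
\end{equation}
Write $e_1=\zeta_i+\zeta_l$ and $e_2=\zeta_i\zeta_l$.
From $\alpha_i=\zeta_iQ_i/(\zeta_i-v)$ and $\beta_i=\zeta_i(\zeta_i-v)/Q_i$ we get
\[
1-\alpha_i\alpha_l=\frac{(1-e_2)(y+ye_2-ve_1)}{e_2P_iP_l},\qquad
1-\beta_i\beta_l=\frac{(1-e_2)(1+e_2-ve_1)}{Q_iQ_l}.
\]
The claim follows because
\begin{align*}
e_2(\omega_i\omega_l-c^2)&=(e_2-ve_1+y)(1-ve_1+ye_2)-c^2e_2\\
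&=(y+ye_2-ve_1)(1+e_2-ve_1).
\end{align*}

The value $\omega=c^2/\omega_i$ corresponds to $(P,Q)=(c/Q_i,c/P_i)$.
By \eqref{PQ} we have $Q_i-c=\beta_i(P_i-c)$, and hence
\[
\prod_l\Bigl(1-\frac{c^2}{\omega_i\omega_l}\Bigr)
=\frac{\Psi(c^2/\omega_i)}{c^r}
=\frac{(P_i-c)Q_i^{-r}-(Q_i-c)P_i^{-r}}{P_i-Q_i}
=\frac{1+\beta_i}{Q_i^r}.
\]
Let $\Gamma=\prod_{i,l}(1-\alpha_i\alpha_l)\prod_{i\neq l}(1-\beta_i\beta_l)$.
Multiply \eqref{pair} over all $i$ and $l$, and divide by $\prod_i(1-\beta_i^2)$.
By \eqref{Qi} and \eqref{AB},
$\prod_{i,l}(1-\zeta_i\zeta_l)=W^2A_r/\prod_i(1-\beta_i)$. Therefore
\[
\Gamma=\frac{W^4A_r^{r+2}}{\prod_i(1-\beta_i)^3}
=\frac{B_r^4A_r^r}{\prod_i(1-\beta_i)^3}.
\]
Squaring and using \eqref{beta} gives
$(A_r^rB_r)^8=(1-r^2y)^3c^{-3r^2}\Gamma^2$, which is \eqref{Br}. \qed

\subsection{Characteristic numbers}\label{SecSegre}

Let $\varphi\in1+u\Complex[[u]]$ define a multiplicative characteristic class, and set
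\[
J_S(V)=\sum_{n\geq0}w^n\int_{S^{[n]}}\varphi(V^{[n]}).
\]
Put $F=\varphi^{\rk V}$ and $u(\zeta)=\kappa-v(\zeta+1/\zeta)$, where now
$\kappa\in v^2\Complex[[v^2]]$. Factor $F(u(\zeta))=F_0F_+(\zeta)F_+(1/\zeta)$ as
before, and in place of \eqref{kw} impose
\[
\kappa=-vF_+'(0),\qquad w=-v^2/F_0.
\]

\begin{theorem}\label{thmC}
Let $R$ be given by \eqref{Rdef} with $H$ replaced by $F_+$.
Then, for $\hat S$ and $\hat V$ as in Theorem~\ref{thmB},
\[
\frac{J_{\hat S}(\hat V)}{J_S(V)}
=\Sz\biggl(\frac{R(\zeta)}{\varphi(u(\zeta))^m}\biggr).
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thmB} with $L=\Os$, $j=0$ and $f(x)=\varphi(\epsilon^{-1}\log x)$,
and replace $(w,v,\kappa)$ by $(\epsilon^2w,\epsilon v,\mathrm e^{\epsilon\kappa})$.
All coefficients become polynomials in $\epsilon$.
By the Hirzebruch--Riemann--Roch theorem, $I_S$ reduces to $J_S$ at $\epsilon=0$.
At the same value, $\epsilon^{-1}\log x(\zeta)$ reduces to $u(\zeta)$ and $H$ to $F_+$.
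The logarithm of the first equation in \eqref{kw}, divided by $\epsilon$, becomes
$\kappa+vF_+'(0)=0$.
\end{proof}

For the total Chern class $\varphi=1+u$ and $\rk V=r+1$, write
$1+u(\zeta)=\la(1-\eta\zeta)(1-\eta/\zeta)$ and $y=\eta^2$.
Then $F_+=(1-\eta\zeta)^{r+1}$ and $\la=1/(1-ry)$, so that
\[
w=-y(1-ry)^{r-1}.
\]
As a function of $\eta$, the series $R$ is the one belonging to $E^r$.
For $m=0$ and $m=1$ the ratio in Theorem~\ref{thmC} is therefore
$A_r^{1/2-m}/B_r$, with $A_r$ and $B_r$ expressed in terms of $y$.
This recovers the part of the Segre--Verlinde correspondence of \cite{GM} that
concerns $K^2$, and Theorem~\ref{thmV} supplies its value in every rank.

As a check, take $r=-2$, which is the case of the Segre numbers of a line bundle.
With $y=\alpha/(1+\alpha)^2$, the ratio for $m=0$ is $1/(1-\alpha^2)$.
In terms of $k=-\alpha/(1-\alpha)$ it equals $(1-k)^2/(1-2k)$, while
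$w=k(1-k)(1-2k)^4/(1-6k+6k^2)^3$.
These are the blow-up factor and the change of variables in Lehn's formula
\cite{Lehn,MOP19,Voisin}.

\end{document}
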